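\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Stable ``Dif=Def'' problem]{Surfaces with stably DIF=DEF real structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two real algebraic surfaces in $\PP^3$ whose real parts lie in
$\R^3$ become deformation equivalent after raising the degree if and only if
their real parts are homeomorphic. In particular, real deformations untie all
knots. For double planes, on the contrary, DIF$\ne$DEF persists when the degree
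is raised.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{real surface} is a compact complex surface $X$ with an
anti-holomorphic involution, its \emph{real structure}. The fixed point set
$X_\R$ is the \emph{real part}. Two real surfaces are \emph{deformation
equivalent} if one can pass from one to the other through real fibers of
finitely many smooth proper equivariant families over a disc. Deformation
equivalent surfaces have diffeomorphic real structures, and hence homeomorphic
real parts. The real DIF=DEF problem asks when these implications can be
reversed inside a given complex deformation class. The class is
\emph{quasi-simple} if the first one can.

The model answer is the theorem of F.~Klein and L.~Schl\"afli \cite{Kl}: a real
cubic surface is determined up to deformation by the topology of its real part.
Quasi-simplicity is known for rational surfaces \cite{DK}, $K3$-surfaces
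\cite{Ni}, and Enriques surfaces \cite{DIK}, among others. V.~Kharlamov and
Vik.~Kulikov \cite{KK} showed that it fails for Campedelli surfaces. In general
type, the positive results known to us rest on rigidity or on a large
fundamental group.

For surfaces of high degree in $\PP^3$, a theorem like Klein's looks
improbable. Starting from degree five, the embedding in $\PP^3$ is determined
by the surface itself, and the components of the real part can be nested,
knotted, and linked. All this is preserved by \emph{rigid isotopies}, that is,
by deformations inside $\PP^3$. We show that, nevertheless, Klein's answer is
the right one after stabilization, at least for real parts contained in $\R^3$.

Let $V$ be a nonsingular irreducible real projective variety whose real part is
nonempty and connected. Fix a real very ample line bundle $L$ on $V$ and a real
section $\rho$ of $L$ without real zeros. The main example is $V=\PP^3$,
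$L=\mathcal O(2)$, $\rho=x_0^2+\dots+x_3^2$. If a nonsingular hypersurface
$X\subset V$ is given by a real section $F$ of $L^k$, its \emph{stabilization}
$X(n)$ is a nonsingular hypersurface given by a small real perturbation of
$F\rho^{n-k}$. For $n\ge\max(k,3)$ it is well defined up to rigid isotopy, and
its real part is isotopic to $X_\R$.

\begin{main}\label{A}
Let $\dim V=3$, and let $X_1,X_2\subset V$ be surfaces as above. Suppose that
their real parts are homeomorphic and that each of them lies in a smooth ball
in $V_\R$. Then there is $N$ such that $X_1(n)$ and $X_2(n)$ are deformation
equivalent whenever $n=2ab$ with $b$ odd and $a,b\ge N$.
\end{main}

These values of $n$ have density one among the even numbers. For them, the
following three conditions on stabilized surfaces with real parts in a ball
are therefore equivalent: \emph{the real parts are homeomorphic; the real
structures are diffeomorphic; the surfaces are deformation equivalent}. The
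hypothesis on the ball holds for every surface in $\PP^3$ whose real part
misses a plane. It holds for every surface on the quadric
$x_1^2+\dots+x_4^2=x_0^2$, since its real part is $S^3$.

By H.~Seifert \cite{Se}, any closed surface in $\R^3$ can be approximated by an
algebraic one. Theorem \ref{A} is the corresponding uniqueness statement: up to
stable deformation, the algebraic model does not depend on the embedding. For
example, tubes around any finite collection of knots appear as real parts in a
single deformation class.

The difference between deformation and rigid isotopy is already large when the
real part has of the order of $d^3$ components, $d$ being the degree.

\begin{main}\label{B}
There is $c>0$ such that, for every large $d$ divisible by $6$, one real
deformation class contains at least $e^{cd^3}$ nonsingular surfaces of degree
$d$ in $\PP^3$ with pairwise non-isotopic real parts.
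\end{main}

For comparison, the Thom--Milnor bound applied to the discriminant shows that
there are at most $e^{O(d^3\log d)}$ isotopy types in degree $d$ altogether.

Theorem \ref{A} is not a formal consequence of raising the degree. In the other
classical family, that of double planes, the answer is the opposite one.

\begin{main}\label{C}
For every $d\ge 8$ divisible by $4$, the class of double planes branched in
degree $d$ is not quasi-simple. Moreover, for every $m$ there are $m$ real
plane curves such that, for all large $d$ divisible by $4$, their
stabilizations of degree $d$ are the branch curves of real double planes which
have diffeomorphic real structures and are pairwise not deformation equivalent.
\end{main}

The three theorems come from one construction, the degeneration of a
hypersurface of degree $ab$ to a $b$-sheeted covering of a hypersurface of
degree $a$. It is due to S.~Mori \cite{Mo}; see also E.~Horikawa \cite{Ho6} and
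F.~Catanese and Y.~Lee \cite{CL}. F.~Bihan \cite{Bi} and A.~Renaudineau
\cite{Re} used it over $\R$ to construct surfaces with large Betti numbers. We
use both sides of the degeneration: as the parameter changes sign, the real
part is reflected in a collar of the auxiliary hypersurface. (For plane sextics
and a conic, this is the reversion of S.~Finashin and V.~Kharlamov \cite{FK}.)
We show that any reflection of constant parity arises in this way in suitable
degrees, and that such reflections connect any two homeomorphic closed surfaces
in $\R^3$. The latter proof uses induction on compressions, as in R.~Fox's
re-embedding theorem \cite{Fo} and in M.~Ozawa's unknotting of surfaces by
twists \cite{Oz}. The passage from isotopy to rigid isotopy in higher degree is
well known, see A.~Nabutovsky \cite{Na}. The diffeomorphisms in Theorem \ref{C}
are obtained by the method of M.~Manetti \cite{Ma2}, in the real form given to
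it in \cite{KK}.

Sections 1 and 2 contain the algebraic part of the argument, and Section 3 the
topological part. Theorems \ref{A} and \ref{B} are proved in Section 4, and
Theorem \ref{C} in Section 5. Section 6 contains a complement and lists what
remains open.

\section{Stabilization of real hypersurfaces}

\subsection{Polynomial functions}
In Sections 1 and 2, $V$ has any dimension $\ge2$. Put $W=V_\R$. Denote by
$\cP_n$ the space of functions $f=F/\rho^n$ on $W$, where $F$ is a real section
of $L^n$. Since $W$ is Zariski dense, $f$ and $n$ determine $F$. We have
$\cP_n\subset\cP_{n+1}$ and $\cP_m\cP_n\subset\cP_{m+n}$. The elements of
$\bigcup\cP_n$ are called \emph{polynomial functions}. They are dense in
$C^\infty(W)$, because $\cP_1$ embeds $W$ in an affine space.

A smooth function on $W$ is \emph{regular} if $0$ is not a critical value. A
\emph{bounding hypersurface} is the zero set of a regular function. Regular
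functions form a $C^1$-open set, and close regular functions have isotopic zero
sets. Hence any bounding hypersurface is isotopic to the zero set of a regular
polynomial function. Let $\cR_n\subset\cP_n$ be the open set of regular
functions.

\subsection{Rigid isotopies}
The next two lemmas are standard.

\begin{lem}\label{codim}
Let $n\ge3$. In each component of $\cR_n$, the functions defining nonsingular
complex hypersurfaces form a dense connected open subset.
\end{lem}

\begin{proof}
Let $p\in V\setminus W$. The sections of $L^n$ take arbitrary $1$-jets at the
two points $p,\bar p$, so the real sections take arbitrary $1$-jets at $p$.
Thus a singularity at $p$ imposes $2\dim V+2$ real conditions, while $p$
depends on $2\dim V$ real parameters. So the singular hypersurfaces form in
$\cR_n$ a closed semialgebraic subset of codimension at least $2$.
\end{proof}

Consequently, each component of $\cR_n$ determines a rigid isotopy class, and
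hence a deformation class. We denote the latter by $[f]_n$, where $f$ is any
function in the component. If $X$ is defined by $f\in\cR_k$, then $X(n)$
belongs to $[f]_n$. Clearly, $[-f]_n=[f]_n$.

\begin{lem}\label{stab}
Let $f_0,f_1$ be regular polynomial functions. If the sets $\{f_0\le0\}$ and
$\{f_1\le0\}$ are ambient isotopic, then $f_0$ and $f_1$ lie in one component
of $\cR_n$ for all large $n$. If the zero sets are ambient isotopic, then
$[f_0]_n=[f_1]_n$ for all large $n$.
\end{lem}

\begin{proof}
The isotopy joins $f_0$, through regular smooth functions, to a function having
everywhere the same sign as $f_1$. The segment from this function to $f_1$ also
consists of regular functions. Approximate the whole path by a broken line with
polynomial vertices. This broken line lies in $\cR_n$ for all large $n$. In the
second statement, since $W$ is connected, the first one applies to $f_1$ or to
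$-f_1$.
\end{proof}

\section{Deformations through coverings}

\subsection{The family}
Let $ab\ge3$. Denote by $\cT_{a,b}$ the affine space of triples $(t,g,\Phi)$,
where $t\in\R$, $g\in\cP_a$, and
$$
\Phi(x,y)=y^b+\sum_{j<b}\varphi_j(x)y^j,\qquad \varphi_j\in\cP_{a(b-j)}.
$$
Write $g=G/\rho^a$ and $\varphi_j=F_j/\rho^{a(b-j)}$. In the total space of
$L^a$, with tautological section $u$, consider the subscheme $X(t,g,\Phi)$
given by
\begin{equation}\label{complex}
G=tu,\qquad u^b+\sum_{j<b}F_ju^j=0.
\end{equation}
The second equation is monic, so these subschemes form a proper family. In the
coordinate $y=u/\rho^a$, the real part is the subset of $W\times\R$ given by
\begin{equation}\label{real}
g(x)=ty,\qquad \Phi(x,y)=0.
\end{equation}
We call a triple \emph{regular} if the system (\ref{real}) has rank two at all
its real solutions. By properness, the regular triples form an open set.

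If $t\ne0$, we can eliminate $u$. Then $X(t,g,\Phi)$ becomes the hypersurface
in $V$ defined by the function
$$
\Phi(x,g(x)/t)\in\cP_{ab},
$$
and the triple is regular if and only if this function is. If $t=0$, then
$X(t,g,\Phi)$ is a $b$-sheeted covering of the hypersurface $G=0$.

\begin{lem}\label{wall}
The class $[\Phi(x,g/t)]_{ab}$ is the same for all triples with $t\ne0$ in a
connected component of the set of regular triples.
\end{lem}

\begin{proof}
The class is locally constant for $t\ne0$. Let $U$ be a convex neighborhood of
a regular triple with $t=0$, consisting of regular triples. It suffices to
compare the two halves $t>0$ and $t<0$ of $U$.

By Bertini's theorem, applied first to $G$ and then to $F_0$, for $t=0$ and
generic coefficients the system (\ref{complex}) has rank two at all its complex
solutions. This condition is Zariski open, so it holds for some real triple
$(0,g,\Phi)\in U$. The varieties $X(t,g,\Phi)$, with $t$ in a small complex
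disc, then form a smooth proper equivariant family. Its real fibers with $t>0$
and $t<0$ represent the two halves.
\end{proof}

\begin{ex}\label{sextic}
Let $V=\PP^3$, $L=\mathcal O(2)$, and $g=(x_1^2+x_2^2+x_3^2-x_0^2)/\rho$. For
$z\in\R\PP^3$ put
$$
\psi_z(x)=1-\frac{\langle x,z\rangle^2}{|x|^2|z|^2}\in\cP_1 .
$$
This function is nonnegative, and its only zero is a nondegenerate minimum at
$z$. Take $z$ on the sphere $g=0$ and $\Phi=y\,((y-1)^2+\psi_z-\delta)$ with a
small $\delta>0$. The triple $(0,g,\Phi)$ is regular. Its real part consists of
the sphere $g=y=0$ and a small sphere around $(z,1)$. For small $t>0$ the
second sphere projects outside the first, and for small $t<0$ inside. So a
sextic with two nested spheres is deformation equivalent to a sextic with two
spheres which are not nested.
\end{ex}

\subsection{Reflections}
Let $\Sigma\subset W$ be a bounding hypersurface with a collar
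$\Sigma\times[-1,1]\subset W$. Let $M$ be a bounding hypersurface lying in the
interior of the collar. Its \emph{reflection} $M^*$ in $\Sigma$ is the image of
$M$ under the map $(\sigma,s)\mapsto(\sigma,-s)$. In general this map does not
extend to $W$.

Let $\varphi$ be a regular function with zero set $M$. The reflection is
\emph{even} if $\varphi(\sigma,1)\varphi(\sigma,-1)>0$ for all
$\sigma\in\Sigma$, and \emph{odd} if this product is negative for all $\sigma$.
If $\Sigma$ is connected, one of the two cases occurs. We consider only even
and odd reflections.

We say that a function $g$ on $W$ is \emph{adapted} to the collar if
$g(\sigma,s)=s$ on it and $|g|>1$ outside.

\begin{lem}\label{approx}
Suppose that $g\in\cP_a$ is adapted to the collar and that the reflection is
even (odd). Then there are an even (odd) $b\ge3$ and a polynomial $\Phi$ such
that $(t,g,\Phi)\in\cT_{a,b}$ is regular for all $|t|\le1$, and the zero sets
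of $f_+=\Phi(x,g)$ and $f_-=\Phi(x,-g)$ are isotopic to $M$ and $M^*$,
respectively. In the even case, $f_\pm>0$ outside the collar.
\end{lem}

\begin{proof}
Put $\epsilon=1$ in the even case and $\epsilon=-1$ in the odd case. Adjusting
$\varphi$ by a nowhere zero factor on the collar, we get a function
$\varphi'(\sigma,y)$ on $\Sigma\times\R$ which has $M$ as a regular zero set,
equals $1$ for $y\ge1$, and equals $\epsilon$ for $y\le-1$. Choose a smooth
function $\Phi_0$ on $W\times\R$ with the same values for $|y|\ge1$ and such
that $\Phi_0((\sigma,s),y)=\varphi'(\sigma,y)$ over the collar.

Let $|t|\le1$. A solution of the system $g=ty$, $\Phi_0=0$ has $|y|<1$, so it
lies over the collar. There the system reads
$$
s=ty,\qquad \varphi'(\sigma,y)=0,
$$
and has rank two. For $t=1$ the solution set projects onto $M$, and for $t=-1$
onto $M^*$. Up to isotopy, these properties persist if $\Phi_0$ is replaced by
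a function which is $C^1$-close to it for $|y|\le1$ and has no zeros with
$|y|\ge1$.

Approximate $\Phi_0$ in the $C^1$-norm on $W\times[-3,3]$ by
$P=\sum_{j\le m}p_j(x)y^j$ with $p_j\in\cP_e$, $e\ge1$. Take a large
$b\ge m+e$ with $(-1)^b=\epsilon$. The term $(y/2)^b$ is $C^1$-small for
$|y|\le1$, has the sign of $P$ for $1\le|y|\le3$, and dominates $P$ for
$|y|\ge3$. Thus $P+(y/2)^b$ is a replacement of the required kind. Put
$\Phi=2^bP+y^b$. Its coefficients belong to the prescribed spaces, since
$e\le b-j$ for $j\le m$.
\end{proof}

The same data serve in higher degrees. For $a'\ge a$ and $b'=b+2l$, put
\begin{equation}\label{raise}
\Phi'=(1+y^2)^l\,\Phi .
\end{equation}
The triples $(t,g,\Phi')\in\cT_{a',b'}$, $|t|\le1$, are regular. The functions
$\Phi'(x,\pm g)$ are positive multiples of $f_\pm$, so they are joined to
$f_\pm$ by segments in $\cR_{a'b'}$.

\begin{prop}\label{reflect}
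Let $f$ and $f^*$ be regular polynomial functions whose zero sets are related,
up to isotopy, by an even (odd) reflection. Then there is $N$ such that
$[f]_{ab}=[f^*]_{ab}$ for all $a,b\ge N$ with $b$ even (odd).
\end{prop}

\begin{proof}
Reversing the coordinate $s$ on some components of the collar does not change
the reflection. Since $\Sigma$ is bounding, we may therefore assume that there
is a smooth adapted function $g_0$. A polynomial function $g$ close to $g_0$ is
adapted to a nearby collar. So, after a small isotopy, Lemma \ref{approx}
applies. By (\ref{raise}) and Lemma \ref{wall}, we have
$[f_+]_{ab}=[f_-]_{ab}$ for all large $a$ and all large $b$ of the given
parity. The functions $f_\pm$ do not depend on these $a$ and $b$, and Lemma
\ref{stab} replaces them by $f$ and $f^*$.
\end{proof}

\section{Reflections of surfaces in the three-sphere}

In this section, a surface is a closed smooth, possibly disconnected, surface
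in $\R^3$ or in $S^3=\R^3\cup\infty$. Such a surface is always bounding. For
surfaces in $\R^3$ we write $M\approx M'$ if they are connected by a finite
sequence of isotopies and of even or odd reflections with collars in $\R^3$.

\begin{thm}\label{top}
If two surfaces $M,M'\subset\R^3$ are homeomorphic, then $M\approx M'$.
\end{thm}

\subsection{Inversions and Heegaard reflections}

\begin{lem}\label{inv}
If a diffeomorphism $h$ of $S^3$ takes $M\subset\R^3$ to $M'\subset\R^3$, then
$M\approx M'$.
\end{lem}

\begin{proof}
The inversion in the unit sphere centered at $p\notin M$ acts on $M$ as a
reflection, with the collar $\varepsilon\le|x-p|\le1/\varepsilon$. Applying it
with $p=h^{-1}(\infty)$ if necessary, we may assume that $h(\infty)=\infty$.
Let $B\subset\R^3$ be a ball containing $M$. By the disc theorem, the embedding
$h|_B$ is isotopic either to the inclusion or to the restriction of an
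inversion centered outside $B$, according to its orientation.
\end{proof}

Thus $\approx$ is well defined for surfaces in $S^3$ considered up to
diffeomorphisms of $S^3$.

A connected surface $\Sigma\subset S^3$ is a \emph{Heegaard surface} if both
its sides are handlebodies; balls count as handlebodies. The union $K$ of
spines of the two sides is a graph, and $S^3\setminus K=\Sigma\times\R$. A
surface disjoint from $K$ can be reflected by $(\sigma,s)\mapsto(\sigma,-s)$.
We write $M\sim M'$ if $M$ and $M'$ are connected by such \emph{Heegaard
reflections} and by diffeomorphisms of $S^3$. Placing $\infty$ on $K$, we see
that $M\sim M'$ implies $M\approx M'$. The advantage of Heegaard reflections is
that they are defined on any arc in general position.

\subsection{Crossing changes}
For each finite collection of integers $g_i\ge0$, fix a union of bouquets of
$g_i$ circles lying in disjoint discs of a plane. We call its regular
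neighborhood \emph{standard}. It consists of handlebodies which lie in disjoint
balls and are bounded by Heegaard surfaces.

\begin{lem}\label{cross}
Let $H\subset S^3$ be a disjoint union of handlebodies. There is a composition
of diffeomorphisms of $S^3$ and Heegaard reflections which is defined on all of
$H$ and takes it to a standard union.
\end{lem}

\begin{proof}
The set $H$ is a regular neighborhood of a disjoint union of bouquets. By
general position, any two embeddings of a graph in $S^3$ are related by
isotopies and crossing changes. So let $\Gamma_+$ and $\Gamma_-$ be the two
resolutions of an immersed graph $\Gamma$ with one double point $p$.

Take a diagram of $\Gamma$ on $S^2$ in which $p$ is a transversal intersection
of the two branches. At each of the other crossings, attach to $S^2$ a small
handle carrying the overpass. We get a Heegaard surface $\Sigma$ which, after
an isotopy, contains $\Gamma$. The graphs $\Gamma_\pm$ are obtained by pushing
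one branch near $p$ to the two sides of $\Sigma$. Therefore the reflection in
$\Sigma$ takes a thin regular neighborhood of $\Gamma_+$ to a regular
neighborhood of $\Gamma_-$. It remains to recall that regular neighborhoods are
unique up to ambient isotopy.
\end{proof}

\subsection{Untying}
We call a surface $M$ \emph{untied} if each of its components is a Heegaard
surface, and there is a finite system of disjoint spheres in $S^3\setminus M$
which cuts $S^3$ into pieces containing at most one component of $M$ each. The
components may still be nested.

Let $M_0$ be a component of such a surface. The piece containing $M_0$ is the
complement of finitely many disjoint balls. These balls are bounded by spheres
of the system, miss $M_0$, and contain all the other components. We call them
the \emph{balls of $M_0$}.

Given an arc $\alpha$ which meets a surface exactly at its two ends, one can
\emph{add a tube} to the surface along $\alpha$.

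\begin{lem}\label{tube}
If $M$ is obtained from an untied surface $M'$ by adding a tube, then
$M\sim M''$ for some untied surface $M''$.
\end{lem}

\begin{proof}
Let $R$ be the component of $S^3\setminus M'$ containing the interior of the
arc. Each component $H_i$ of $S^3\setminus R$ is a side of a component of $M'$,
hence a handlebody. Let $Q$ be the union, over all $i$, of those balls of
$\partial H_i$ which lie in $H_i$. Let $H$ be the union of the $H_i$ and a
neighborhood of the arc. Then $H$ is a disjoint union of handlebodies, $Q$ lies
in its interior, and
$$
M=\partial H\cup(M'\cap Q).
$$

Apply to $H$ the map $h$ given by Lemma \ref{cross}, and put $M''=h(M)$. The
components of $h(\partial H)$ are Heegaard surfaces. So are the components in
$h(Q)$, since an embedding of a ball extends to a diffeomorphism of $S^3$. A
splitting system for $M''$ is formed by the boundaries of disjoint balls around
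the components of $h(H)$, together with the images of the spheres of the old
system lying in $Q$, including $\partial Q$.
\end{proof}

\begin{lem}\label{untie}
For every surface $M\subset S^3$ there is an untied surface $M''$ with
$M\sim M''$.
\end{lem}

\begin{proof}
We use induction on $\sum(2g-1)$, the sum being taken over the components of
genus $g>0$. A union of spheres is untied: use Alexander's theorem, and take
for the system two parallel copies of each component.

Suppose that $M$ has a component of positive genus. By the loop theorem and the
usual innermost circle argument, there is a disc which meets $M$ exactly along
its boundary, this boundary being essential in $M$. Compression along the disc
gives a surface $M'$ with a smaller sum, and $M$ is obtained from $M'$ by
adding a tube along an arc $\alpha$.

By induction, a sequence of diffeomorphisms and Heegaard reflections takes $M'$
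to an untied surface. We carry $\alpha$ along this sequence. Before each
reflection, we move $\alpha$ slightly off the graph $K$, keeping it fixed near
its ends, and make the tube so thin that it misses $K$. This changes the tubed
surface only by an isotopy, and the reflection then applies to it. Thus $M$ is
related by $\sim$ to an untied surface with one tube added, and Lemma
\ref{tube} completes the proof.
\end{proof}

\subsection{Removing the nests}

\begin{proof}[Proof of Theorem \ref{top}]
By Lemma \ref{untie}, we may assume that $M$ is untied. Choose $\infty$ off $M$
and off the splitting spheres. The \emph{depth} of a component is the number of
other components which enclose it in $\R^3$.

Suppose that a component $M_0$ encloses other components. Then one of the balls
of $M_0$ lies inside $M_0$ and contains a component. In this ball, take an
innermost sphere of the system among those which enclose a component. It bounds
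a ball $B$ containing exactly one component $M_1$. Let $M_2$ be the innermost
component enclosing $B$.

Put $\Sigma=M\setminus M_1$, and take a collar of $\Sigma$ so thin that it
misses the splitting spheres. Shrink $B$ and move it, in the complement of
$\Sigma$, into the inner half of the collar of $M_2$. Now $M$ lies in the collar
of $\Sigma$. The reflection is odd, because a defining function of $M$ changes
sign across each component of $\Sigma$. It fixes $\Sigma$ and takes $B$ to the
outside of $M_2$. The resulting surface is untied (add the new $\partial B$ to
the system), and the sum of the depths has decreased by one.

Repeating this step, we reach an untied surface without nests. It bounds a
disjoint union of handlebodies. By Lemma \ref{cross}, it is equivalent to the
boundary of a standard union, and the latter depends only on the genera of the
components of $M$.
\end{proof}

\section{``Dif=Def'' after stabilization}

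\subsection{Proof of Theorem \ref{A}}
Since $W$ is connected, after an isotopy the two real parts lie in one ball.
Identify its interior with $\R^3$. By Theorem \ref{top}, the real parts are
connected by a finite chain of isotopies and reflections. These are also
isotopies and reflections in $W$. Represent each surface of the chain, up to
isotopy, by a regular polynomial function, using the equations of $X_1$ and
$X_2$ at the ends. Choose $N$ so large that Lemma \ref{stab} and Proposition
\ref{reflect} apply at every step.

Let $n=2ab$ with $b$ odd and $a,b\ge N$. For the odd reflections use the
factorization $n=(2a)\cdot b$, and for the even ones $n=a\cdot(2b)$. All the
functions $f$ of the chain then have the same class $[f]_n$. \qed

\smallskip
To check the claim on density made in the Introduction, fix $T$. An even number
$n\ge2NT$ has the required form as soon as it has an odd prime factor $p$ with
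$N\le p\le T$. Among the even numbers, those without such a factor have density
$\prod(1-1/p)$, and this product tends to $0$ as $T\to\infty$.

\subsection{Passing small spheres through a surface}
In the rest of this section, $V=\PP^3$ and $L=\mathcal O(2)$. We repeat Example
\ref{sextic} at many points while keeping control of the degree.

Let $\gamma\in\cR_e$, and let $P_1,\dots,P_m$ be points of its zero set $S$.
For $s\in\{+,-\}^m$, denote by $M_s$ the union of $S$ and $m$ small spheres,
the $i$-th sphere lying near $P_i$ on the side where $\gamma$ has sign $s_i$.

\begin{prop}\label{spheres}
Suppose that $P_1,\dots,P_m$ impose independent conditions on $\cP_k$, and let
$a\ge e+2k+2$. Then one deformation class contains, for each $s$, a nonsingular
surface of degree $6a$ with real part isotopic to $M_s$.
\end{prop}

\begin{proof}
For a finite set $Z$, let $\cN(Z)$ be the convex set of nonnegative polynomial
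functions which vanish exactly on $Z$ and have nondegenerate Hessians there.

Choose small disjoint balls $B_i\ni P_i$, each cut by $S$ into two half-balls.
Let $Z=\{z_i\}$ be a nonempty subset of their union with at most one point in
each. It imposes independent conditions on $\cP_k$, so there are
$\lambda_i\in\cP_k$ with $\lambda_i(z_j)=\delta_{ij}$ and $\sum\lambda_i=1$.
The products $\lambda_i\ell$, where $\ell\in\cP_1$ and $\ell(z_i)=0$, have $Z$
as their common zero set, and their differentials span the cotangent space at
each $z_i$. Fix a scalar product on $\cP_{k+1}$, and let $q_Z$ be the sum of
the squares of an orthonormal basis of the subspace vanishing on $Z$. Then
$q_Z\in\cN(Z)\cap\cP_{2k+2}$, and $q_Z$ depends continuously on $Z$. Put
$q_\emptyset=1$.

Now let $Z$ have one point in each of the open half-balls prescribed by $s$,
and let $q\in\cN(Z)\cap\cP_{3a-e}$. A function $h\in\cP_{3a-e}$ close to $q$ is
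strictly convex in small neighborhoods of the $z_i$ and positive elsewhere. If
its minimum in each neighborhood is negative, then $\gamma h$ is regular, with
zero set isotopic to $M_s$. Any two such $h$ sufficiently close to $q$ can be
joined through functions of the same kind: subtract a small constant to make
both negative on $Z$, and take the segment. So $q$ determines a component of
$\cR_{3a}$, and this component is locally constant in $(Z,q)$. By the convexity
of $\cN(Z)$ and the continuity of $q_Z$, it depends only on $s$. Denote it by
$C_s$.

It suffices to show that a change of one sign $s_i$ preserves the deformation
class of $C_s$. Let $Z'$ consist of the points $z_j$ with $j\ne i$. For a small
$\delta'>0$, the function
$$
g=\gamma\,(q_{Z'}-\delta')\in\cP_a
$$
is regular and has the sign of $\gamma$ on $B_i$. Choose a path $z(t)\in B_i$,
$|t|\le t_0$, of noncritical points of $g$ with $g(z(t))=t$, and put
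$$
\Phi_t=y\,\bigl((y-1)^2+\psi_{z(t)}-\delta\bigr).
$$
The only zero of $(y-1)^2+\psi_{z(t)}$ is the nondegenerate minimum $(z(t),1)$,
which is a nonsingular point of the hypersurface $g=ty$. Hence, for all small
$\delta>0$ and all $|t|\le t_0$, the triple $(t,g,\Phi_t)\in\cT_{a,3}$ is
regular. By Lemma \ref{wall}, the values $t=\pm t_0$ give the same deformation
class.

For these two values,
$$
t\,\Phi_t(x,g/t)=\gamma\,(q_{Z'}-\delta')(p-\delta),\qquad
p=(g/t-1)^2+\psi_{z(t)}\in\cN(\{z(t)\}).
$$
Keep $p$ fixed and let $\delta$ and $\delta'$ decrease to $0$ in the product.
The product remains regular. Its factor $h=(q_{Z'}-\delta')(p-\delta)$ is
negative on $Z=Z'\cup\{z(t)\}$ and tends to $q_{Z'}p\in\cN(Z)\cap\cP_{3a-e}$.
So the product lies in $C_s$, with $s_i$ equal to the sign of $t$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
In $\R^3$, with coordinates $v_1,v_2,v_3$, consider the two ellipses
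$$
\begin{array}{ll}
E_+: & v_3=0,\quad \frac49(v_1-1)^2+4v_2^2=1,\\[3pt]
E_-: & v_2=0,\quad \frac49(v_1+1)^2+4v_3^2=1.
\end{array}
$$
The cube $[-1,1]^3$ contains one half of each, and these halves are clasped.
Choose a polynomial $A$, of some degree $2e_0$, with positive definite leading
form, whose zero set is regular and $C^1$-close to the boundary of a thin
tubular neighborhood of $E_+\cup E_-$. This zero set is transversal to the
planes $v_1=\pm1$ and lies in the region $|v_2|,|v_3|<1$.

Let $T_r$ be the Chebyshev polynomial of degree $r$, and let
$$
\tau(x)=(T_r(x_1),T_r(x_2),T_r(x_3)).
$$
The critical values of $T_r$ are $\pm1$. Hence $A\circ\tau$ defines a function
$\gamma\in\cR_{e_0r}$, which has no zeros at infinity. The preimage of the cube
consists of $r^3$ cells, adjacent cells being mapped as mirror copies. So the
zero set $S$ of $\gamma$ bounds $r^2$ chains of solid tori running in the
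$x_1$-direction, each chain having $r+1$ members. Consecutive members of a
chain have linking number $\pm1$, and all the other linking numbers vanish.

Take a point of the open cube on the torus around $E_+$. Its preimage under
$\tau$ is an $r\times r\times r$ product grid. The grid imposes independent
conditions on polynomials of degree $3(r-1)$, and so on $\cP_{2r}$. Each torus
of $S$ contains at most two of its points. Select $m\ge r^3/2$ points of the
grid lying on different tori. By Proposition \ref{spheres}, for
$a\ge(e_0+4)r+2$ all the $2^m$ surfaces $M_s$ are realized in one deformation
class in degree $6a$.

The vector $s$ records which of the solid tori contain a small sphere. Each
torus of $S$ bounds only one solid torus in $\R\PP^3$, since its other side
contains a projective plane. Therefore an isotopy from $M_s$ to $M_{s'}$
permutes the solid tori. The permutation preserves the linking numbers up to
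sign, and together with $s$ it determines $s'$. There are at most
$2^{r^2}(r^2)!$ such permutations. So the number of isotopy types is at least
$$
\frac{2^{r^3/2}}{2^{r^2}(r^2)!}=2^{\,r^3/2-O(r^2\log r)}.
$$
It remains to take $a=d/6$ and $r=\lfloor(a-2)/(e_0+4)\rfloor$. \qed

\section{Double planes: ``Dif$\ne$Def''}

Here $V=\PP^2$ and $L=\mathcal O(2)$. Let $b\ge4$ be even. To a function
$f=F/\rho^b$ defining a nonsingular curve of degree $2b$ we associate the real
double plane $w^2+F=0$. Its real part is the double of $\{f\le0\}$. By Lemma
\ref{codim}, each component of $\cR_b$ determines such a surface up to
deformation. We denote it by $Y_b(f)$, where $f$ is any function in the
component.

\subsection{Reflection in a conic}
Let $G$ be a positive multiple of $x_1^2+x_2^2-x_0^2$, so large that
$g=G/\rho$ is adapted to a collar of the real conic. Thus $g>0$ outside the
conic.

\begin{lem}\label{dif}
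If $(t,g,\Phi)\in\cT_{1,b}$ is regular for $|t|\le t_0$, then the two surfaces
$Y_b(\Phi(x,\pm g/t_0))$ have diffeomorphic real structures.
\end{lem}

\begin{proof}
After a small perturbation of $\Phi$, the curve $X(0,g,\Phi)$ is nonsingular.
Consider the surfaces $Y_t\subset\PP(1,1,1,2,b)$ given by
$$
G=tu,\qquad w^2+u^b+\sum_{j<b}F_ju^j=0 .
$$
For small real $t\ne0$, they represent the two double planes in question. The
surface $Y_0$ is singular only at the points $(0:0:0:1:\pm i)$. Since $b$ is
even, these are two distinct conjugate points. Near each of them, the family is
$\{G(x)=t\}/\{\pm1\}$.

These are the $T(-4)$-singularities of \cite[Section 3.4]{KK}, and we conclude
as there. Outside conjugate Milnor neighborhoods of the two points, the family
is equivariantly trivial. In the first neighborhood, transport along a
half-circle from $t$ to $-t$ gives a diffeomorphism of the Milnor fibers which
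agrees with this trivialization near the boundary. In the second neighborhood,
use the conjugate diffeomorphism. Together they form an equivariant
diffeomorphism $Y_t\to Y_{-t}$.
\end{proof}

\subsection{A deformation invariant}
We use a theorem of Manetti \cite{Ma1}, which for $b=4$ goes back to Horikawa
\cite{Ho1}: \emph{for even $b\ge4$, the minimal surfaces whose canonical model
is a double covering of $\PP^2$ branched in degree $2b$ form a connected
component of the moduli space}.

Let $Y$ be a real surface from this component, with $Y_\R$ orientable. The map
$\pi:Y\to\PP^2$ is given by the complete linear system $|H|$, where $H$ is the
unique class with $(b-3)H=K_Y$. So $\pi$ is real, and the canonical model has a
real equation $w^2+F=0$.

Different components of $Y_\R$ have disjoint images in $\R\PP^2$. Indeed, the
exceptional divisor over a rational double point is a tree of rational curves,
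so its real part is connected or empty. Hence different components of $Y_\R$
map onto different components of the real part of the canonical model. Each of
the latter meets $w=0$: otherwise it would cover $\R\PP^2$, and $Y_\R$ would
consist of two projective planes. So each is invariant under $w\mapsto-w$, which
proves the claim.

We say that a component $M_1$ of $Y_\R$ \emph{encloses} another component $M_2$
if, for $p\in\pi(M_2)$, the map $\pi:M_1\to\R\PP^2\setminus\{p\}$ is not
null-homotopic. If the branch curve is nonsingular, this means that $\pi(M_2)$
lies in a hole of $\pi(M_1)$.

\begin{lem}\label{enclose}
The number of pairs $(M_1,M_2)$ such that $M_1$ encloses $M_2$ is a real
deformation invariant of $Y$.
\end{lem}

\begin{proof}
By Manetti's theorem, the preceding discussion applies to every real fiber of a
real deformation. Since $h^0(H)=3$ on all the fibers, the maps $\pi$ can be
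chosen, locally, to depend continuously on the parameter. The images of
different components stay disjoint, so the relation is locally constant.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Put $b=d/2$. Take a point $z$ on the real conic, define $\psi_z$ as in Example
\ref{sextic}, and put
$$
\Phi=(y^2-1)\,\bigl((y-2)^2+\psi_z-\delta\bigr)\,(1+y^2)^{(b-4)/2}
$$
with a small $\delta>0$. The triples $(t,g,\Phi)$ with small $|t|$ are regular.
For $t\ne0$, the set $\Phi(x,g/t)\le0$ consists of an annulus along the conic
and a disc. The disc lies in the hole of the annulus if and only if $t<0$. By
Lemmas \ref{dif} and \ref{enclose}, the two double planes have diffeomorphic
real structures and are not deformation equivalent.

For the second statement, let $1\le j\le m$. In the collar of the conic, take
$j$ disjoint annuli parallel to the conic. In a disc lying between them and the
outer boundary of the collar, take $2m-j$ concentric annuli. The boundary $M_j$
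of these $2m$ annuli has an even reflection, and for every $j$ the curve
$M_j^*$ bounds a single nest of $2m$ annuli.

Let $f_{j,\pm}$ be the functions given for $M_j$ by Lemma \ref{approx}, and let
$b$ be even and large. By (\ref{raise}) and Lemma \ref{dif}, the surfaces
$Y_b(f_{j,+})$ and $Y_b(f_{j,-})$ have diffeomorphic real structures. By Lemma
\ref{stab}, all the $Y_b(f_{j,-})$ are deformation equivalent. Hence all the
$Y_b(f_{j,+})$ have diffeomorphic real structures. The invariant of Lemma
\ref{enclose} takes on them the values
$$
\binom j2+\binom{2m-j}2,\qquad 1\le j\le m,
$$
which are pairwise distinct. \qed

\section{Final remarks}

\subsection{Tubes around graphs}
For boundaries of handlebodies, the hypothesis on the ball in Theorem \ref{A}
can be relaxed. \emph{The conclusion holds, for any threefold $V$ as above, if
the two real parts bound regular neighborhoods of homotopic embeddings of a
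graph in $W$.} Indeed, let $\Gamma$ be an immersed graph with one double point.
Flatten its vertices and push it, along a field normal to the edges and to the
planes of the vertices, into the boundary of a regular neighborhood of itself.
We see that $\Gamma$ lies on a bounding surface. As in Lemma \ref{cross}, the
reflection in this surface performs the crossing change. It is even, so
Proposition \ref{reflect} applies.

\subsection{What remains open}
Theorem \ref{A} is a stable statement. It does not decide whether the whole
class of surfaces of a given degree in $\PP^3$ is quasi-simple, since a maximal
surface, for example, is not a stabilization of a surface of lower degree. We
give no estimate for $N$. The construction needs composite degrees, and it says
nothing about surfaces of prime degree. Finally, the proof of Theorem \ref{top}
uses the freedom to put $\infty$ in any component of $S^3\setminus M$. We do not
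know the stable deformation classification of the surfaces whose real part
cannot be moved into a ball in $\R\PP^3$.

\end{document}
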